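\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\LE}{LE}
\DeclareMathOperator{\SL}{SL}
\newcommand{\Zzz}{\mathbb{Z}}
\newcommand{\Rrr}{\mathbb{R}}
\newcommand{\Ppp}{\mathbb{P}}
\newcommand{\Eee}{\mathbb{E}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\Sing}{\mathfrak{S}}
\newcommand{\Maj}{\mathfrak{M}}

\begin{document}

\title{The Smallest Poset with a Given Number\\ of Linear Extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the least size $\mu(m)$ of a poset with exactly $m$ linear
extensions, a quantity considered by Tenner, by Kravitz and Sah, and by
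Chan and Pak. We prove that $\mu(m) = (1+o(1)) \log m/\log\log m$.
The best earlier upper bound was $O(\log m)$. It follows that every
positive integer up to $n^{(1-o(1))n}$ is the number of linear extensions
of an $n$-element poset.
\end{abstract}

\section{Introduction}

For a finite poset $P$ let $e(P)$ denote its number of linear extensions.
Define
$$ \mu(m) = \min\{|P| \: : \: e(P) = m\}
   \qquad\text{and}\qquad
   \LE(n) = \{e(P) \: : \: |P| = n\} . $$
The inequality $e(P) \leq |P|!$ gives
$\mu(m) \geq (1-o(1)) \log m/\log\log m$.
Chan and Pak~\cite[Section~1.2]{Chan_Pak} call the asymptotics of
$\mu(m)$ an important open problem. The following upper bounds are known.
\begin{enumerate}[(i)]
\item
Tenner~\cite{Tenner} proved that $\mu(m) \leq 2\sqrt{m}$.
\item
Kravitz and Sah~\cite{Kravitz_Sah} proved that
$\mu(m) = O(\log m \log\log m)$ using continued fractions.
They conjectured that $\mu(m) = O(\log m)$.
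\item
Chan and Pak~\cite{Chan_Pak} deduced this conjecture for almost all $m$
from the work of Bourgain and Kontorovich~\cite{B_K}.
\item
The conjecture for all $m$ follows from Zaremba's conjecture, which is the
subject of recent preprints of Shkredov~\cite{Shkredov} and
Zhang~\cite{Zhang}. The latter gives a proof for all denominators.
\end{enumerate}
The posets behind (ii)--(iv) have width two. Such a poset satisfies
$e(P) \leq 2^{|P|}$, so these methods stop at the order $\log m$.
We show that the trivial lower bound is the correct one.

\begin{theorem}
\label{theorem_main}
As $m$ tends to infinity,
$$ \mu(m) = (1+o(1)) \cdot \frac{\log m}{\log\log m} . $$
\end{theorem}

Since $\LE(n) \subseteq \LE(n+1)$, we obtain the next statement.

\begin{corollary}
\label{corollary_main}
For every $\varepsilon > 0$ and all large $n$, the set $\LE(n)$ contains
every positive integer up to $n^{(1-\varepsilon)n}$. In particular,
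$|\LE(n)| = n^{(1-o(1))n}$.
\end{corollary}

Kravitz and Sah~\cite[Problems~7.5 and~7.6]{Kravitz_Sah} asked for the
size of $\LE(n)$, and for the length of the longest initial interval in
which it has a given positive density. The corollary determines the
logarithms of both quantities asymptotically.

Our starting point is the method that Ehrenborg and Fox~\cite{E_F},
following Chebikin et al.~\cite{C_E_P_R}, apply to the descent set
statistic $\beta_{n}(S)$. This statistic counts the linear extensions of a
poset whose Hasse diagram is a path. They change one cover relation at a
time. MacMahon's multiplication theorem expresses the effect as a product,
and the divisibility of this product controls how the values are
distributed among residue classes. We design posets in which changing one
relation has an effect of prescribed $2$-adic valuation; see
Lemma~\ref{lemma_flip}. This produces a very dense set of values, and the
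circle method then reaches every integer.

Several other ideas have earlier sources. Deleting one relation from an
ordinal sum is the basic operation in~\cite{Kravitz_Sah}, and our pendant
elements are close to the hybrid sums of~\cite{Chan_Pak}. Brightwell and
Winkler~\cite{B_W} used divisibility to isolate selected linear
extensions. The circle method was combined with expansion in $\SL_{2}$
in~\cite{B_K}. We use no result on Zaremba's conjecture.

Section~\ref{section_preliminaries} collects the tools.
In Section~\ref{section_wide} we construct a poset that has many linear
extensions and satisfies a coprimality condition. From copies of it we
assemble a family of posets in Section~\ref{section_posets}, whose
arithmetic is studied in Section~\ref{section_matrices}.
Section~\ref{section_circle} contains the circle method argument, and
Theorem~\ref{theorem_main} is proved in Section~\ref{section_proof}.
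The last section lists some questions.

\section{Preliminaries}
\label{section_preliminaries}

Fix $0 < \varepsilon < 1$ and let $m$ be large. Throughout we write
$$ \Lambda = \log m \qquad\text{and}\qquad
   \lambda = \lceil \log \Lambda \rceil . $$
Constants implied by $O$, $\ll$ and $\asymp$ may depend on $\varepsilon$.
Let $[n] = \{1, \ldots, n\}$. For a vector or matrix $u$, let $|u|$ be the
sum of the absolute values of its entries. Call $u$ {\em primitive} if its
entries are integers with greatest common divisor $1$.

A {\em block} is a finite poset $B$ with exactly two maximal elements $z$
and $z'$, of which $z$ is distinguished. Its {\em vector} is
$(e(B-z), e(B-z'))$ and its {\em type} is $(a,b) = (e(B), e(B-z))$.
Thus the vector is $(b,a-b)$. Adjoining a new minimum, which we call
{\em padding}, does not change the type. Adjoining an element above
everything except one of $z$ and $z'$ gives a block whose vector is
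multiplied by
$$ E_{1} = \begin{pmatrix} 1 & 0 \\ 1 & 1 \end{pmatrix}
   \qquad\text{or}\qquad
   E_{2} = \begin{pmatrix} 1 & 1 \\ 0 & 1 \end{pmatrix} . $$
By the Euclidean algorithm, each positive primitive vector
$v \in \Zzz^{2}$ is obtained from $(1,1)$ by a unique word in $E_{1}$ and
$E_{2}$. Let $\len(v)$ be the length of this word. Then $\len(b,a-b)+2$ is
the sum of the partial quotients of $b/a$. Starting from a two-element
antichain, we recover a result of~\cite{Kravitz_Sah}.

\begin{lemma}[Kravitz--Sah]
\label{lemma_KS}
Every positive primitive vector $v$ is the vector of a block with
$\len(v)+2$ elements.
\end{lemma}

The next lemma is a variant of estimates in~\cite{Kravitz_Sah,Larcher}.
Here $\sigma(a)$ is the sum of the divisors of~$a$.

\begin{lemma}
\label{lemma_length}
For integers $a, S \geq 2$, the number of $b \in [a-1]$ coprime to $a$
with $\len(b,a-b) > S$ is $O(\sigma(a) \log a \cdot (\log S)/S)$.
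\end{lemma}
\begin{proof}
Suppose that a partial quotient of $b/a$ is at least $t$. The preceding
convergent gives positive integers $x$ and $y$ with $xy \leq a/t$ and
$bx \equiv \pm y \bmod a$. Different positions in the continued fraction
give different $y$. For fixed $x$ and $y$, with $d = \gcd(x,a)$, there are
at most $2d$ such $b$, and none unless $d$ divides $y$. Hence the number
of partial quotients of size at least $t$, summed over all $b$, is at most
$$ \sum_{d \mid a} 2d \cdot \frac{a}{td^{2}} \cdot (1+\log a)
   = \frac{2\sigma(a)(1+\log a)}{t} . $$
Now sum over $t \in [S]$. Each $b$ in the statement contributes at least
$S$.
\end{proof}

\begin{lemma}
\label{lemma_sieve}
Consider events indexed by at most $\Lambda^{2}$ primes $p$, and numbers
$0 \leq \rho_{p} \leq 1/p$. Assume that for each set of indices, the
probability that all the corresponding events occur is within
$2^{1-\lambda^{3}}$ of the product of their $\rho_{p}$. Then with
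probability $\gg 1/\lambda$ no event occurs.
\end{lemma}
\begin{proof}
By Mertens' theorems, $\sum \rho_{p} \leq \log\lambda + O(1)$ and
$\prod (1-\rho_{p}) \gg 1/\lambda$. Apply the Bonferroni inequalities at
order $\lambda$. The desired probability differs from this product by
$$ O\left( \frac{(\log\lambda+O(1))^{\lambda}}{\lambda!}
        + \Lambda^{2\lambda} \cdot 2^{-\lambda^{3}} \right)
   = o(1/\lambda) . \qedhere $$
\end{proof}

\begin{lemma}
\label{lemma_primitive}
Let $u$ and $u'$ be linearly independent integer vectors whose entries
have absolute value at most $\exp(O(\Lambda))$. Assume that $(u,u')$ is
primitive and that $u$ has an odd entry. Let $j$ be an integer with
$\lambda^{3} \leq j \leq \lambda^{13}$. Then a proportion $\gg 1/\lambda$
of the odd $b \in [2^{j}]$ have the following two properties: the vector
$bu + 2^{j}u'$ is primitive, and there is a block of type $(2^{j},b)$ with
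exactly $j\lambda^{2}$ elements.
\end{lemma}
\begin{proof}
Fix a non-zero $2 \times 2$ minor of the two vectors. A prime dividing
$bu + 2^{j}u'$ is odd and divides this minor. There are $O(\Lambda)$ such
primes, and each excludes at most one residue class of~$b$. By
Lemma~\ref{lemma_sieve} the first property holds for a proportion
$\gg 1/\lambda$. By Lemmas~\ref{lemma_KS} and~\ref{lemma_length} and
padding, the second fails for a proportion
$O((\log\lambda)/\lambda^{2})$.
\end{proof}

A {\em random word} of length $\ell$ is a product of $\ell$ independent
matrices, each uniform on $\{\mathrm{Id}, E_{1}, E_{2}\}$. We use
Selberg's theorem~\cite{Selberg} in the following standard form.

\begin{theorem}[Selberg]
\label{theorem_Selberg}
There is an absolute constant $c_{0} > 0$ with the following property.
If $d \geq 1$, the group $\SL_{2}(\Zzz/d\Zzz)$ acts transitively on a set
$\Omega$, and $\gamma$ is a random word of length $\ell$, then
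$$ \left| \Ppp(\gamma x = y) - \frac{1}{|\Omega|} \right|
   \leq \exp(-c_{0}\ell) \qquad\text{for all } x,y \in \Omega . $$
\end{theorem}

Indeed, $\SL_{2}(\Zzz)$ has property $(\tau)$ with respect to its
congruence subgroups; see~\cite[Sections~4.3 and~4.4]{Lubotzky}. So
$E_{1}$ or $E_{2}$ moves each unit vector of mean zero in $L^{2}(\Omega)$
by a distance bounded below by an absolute constant. Hence
$(\mathrm{Id}+E_{1}+E_{2})/3$ has norm at most $\exp(-c_{0})$ on these
vectors.

\section{Blocks with many linear extensions}
\label{section_wide}

Almost all elements of our final poset lie in copies of the following
block.

\begin{proposition}
\label{proposition_wide}
Let $\Lambda^{1/2} \leq T \leq \Lambda$. There is a block with at most
$(1+\varepsilon) T/\log T$ elements whose type $(a,b)$ is primitive and
satisfies $\log a = T + O(\lambda^{3})$.
\end{proposition}
\begin{proof}
Fix an integer $r \geq 2/\varepsilon$. Consider a poset $W$ on $n$
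elements with a marked element $c$ that is followed by at most $r$
elements in every linear extension. Let $e_{s}$ count the linear
extensions in which exactly $s$ elements follow $c$.

Define a {\em step} as follows. Adjoin a chain
$z_{1} < \cdots < z_{r} < c$, and an element $c'$ below all of $W$ and
incomparable to the $z_{i}$. The number of linear extensions in which
exactly $r-j$ elements precede $c'$ is
\begin{equation}
\label{equation_step}
\sum_{s=0}^{r} e_{s} \cdot \binom{n-1-s+j}{j}, \qquad 0 \leq j \leq r .
\end{equation}
Complete the step by dualizing and marking $c'$. The polynomials
$\binom{x+j}{j}$ for $0 \leq j \leq r$, evaluated at $r+1$ consecutive
integers, form a matrix of determinant $\pm 1$. The same holds for the
polynomials $\binom{x}{j}$. Hence a step preserves the primitivity of
$(e_{0}, \ldots, e_{r})$.

The new number of linear extensions is
$\sum_{s} e_{s} \binom{n-s+r}{r}$, which lies between $\binom{n}{r} e(W)$
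and $\binom{n+r}{r} e(W)$. Start with a single element and perform steps
until $\log e(W) \geq T$. At that point $\log e(W)$ equals both
$\frac{r}{r+1} n \log n + O(n)$ and $T + O(\lambda)$. Thus
$n = (1+1/r+o(1)) T/\log T$.

Next pad with $t$ elements and perform one more step. The result has
$\sum_{s} e_{s} \binom{n+t-s+r}{r}$ linear extensions. No prime $p$
divides this number for all $t \geq 0$, since taking differences would
show that $p$ divides $\sum_{s} e_{s}\binom{n-s+r}{j}$ for all
$j \leq r$. Modulo $p$ the number has period $p^{r}$ in $t$. By the
Chinese Remainder Theorem, some $t = O(1)$ makes it coprime to $r!$.

Let $X$ denote the position of the marked element, and let $S_{i}$ be the
sum of $X^{i}$ over all linear extensions. By~\eqref{equation_step}, $X$
is not constant. The Vandermonde determinant of $r+1$ consecutive integers
has no prime factor larger than $r$, and $S_{0}$ is coprime to $r!$. Hence
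$(S_{0}, \ldots, S_{r})$ is primitive and $S_{0}$ is odd.

We now shorten this vector. Suppose that $(S_{0}, \ldots, S_{i})$ is
primitive, where $i \geq 2$. Put a block $B$ of type $(a,b)$ below the
whole poset, where $a = 2^{\lambda^{3}}$. Adjoin an element above $B-z$
and below the marked element. Each old linear extension gives $aX+b$ new
ones, and $X$ increases by a constant. So after a unitriangular integer
transformation, the new vector $(S_{0}, \ldots, S_{i-1})$ equals
$$ b \cdot (S_{0}, \ldots, S_{i-1}) + a \cdot (S_{1}, \ldots, S_{i}) , $$
in terms of the old values. The two vectors are independent because
$S_{0}S_{2} > S_{1}^{2}$. By Lemma~\ref{lemma_primitive} some $B$ with
$\lambda^{5}$ elements makes the new vector primitive. Also $S_{0}$ stays
odd and $X$ stays non-constant.

After $r-1$ repetitions the pair $(S_{0},S_{1})$ is primitive. Adjoin a
minimal element $z$ below the marked element, dualize, and adjoin an
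element above everything except $z$. This gives a block with vector
$(S_{0},S_{1})$. Since $\log e(W)$ first reached $T$, the size has grown
by $O(\lambda^{5})$ and $\log e$ by $O(\lambda^{3})$.
\end{proof}

\section{The posets $P_{H}$}
\label{section_posets}

Set $N = \lambda^{4}$, $h_{0} = \lambda^{5}$ and $h = \lambda^{12}$.
Apply Proposition~\ref{proposition_wide} with
$T = (\Lambda - \Lambda/\lambda^{3})/(N+1)$, and let $g$ be the size of
the resulting block plus $\lambda^{6}$. The integer
$$ d_{0} = 2^{h_{0}} \cdot \prod_{|i| < N} |i(g+1)+1| $$
has logarithm $O(\lambda^{5})$. By Theorem~\ref{theorem_Selberg}, some word
of length $O(\lambda^{5})$ takes the vector of the block to $(1,-1)$
modulo $d_{0}$. After applying this word and padding, we have a block with
exactly $g$ elements whose type $(q,q')$ satisfies
\begin{equation}
\label{equation_q}
\gcd(q,q') = 1, \qquad d_{0} \mid q, \qquad
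\log q^{N+1} = \Lambda - \Lambda/\lambda^{3} + O(\lambda^{9}) .
\end{equation}
Let $k = \lfloor (\log_{2} q)/(h+5h_{0}) \rfloor$, so that
$k \asymp \Lambda/\lambda^{16}$.

Our posets consist of the elements in Table~\ref{table_pendants}, called
{\em pendants}, together with a block $B_{f}$ of type $(a_{f},b_{f})$ for
each pendant $f$. The pendants $x$, $\omega$, $t$ and $y$ are called
{\em small}. Their blocks will be chosen in
Proposition~\ref{proposition_primitive}, and those of $\pi_{1}$ and
$\pi_{2}$ in Section~\ref{section_proof}. All the sizes are fixed now.

\begin{table}[ht]
$$
\begin{array}{l | l | l | l | l}
 & \text{pendant} & \text{indices} & \text{type of block}
 & \text{size of block} \\ \hline
\text{lower} & x(i,s,I,j)
 & i \in [3],\ 0 \leq s \leq N, & (2^{h_{0}+j}, \text{odd})
 & (h_{0}+j)\lambda^{2} \\
 & & I \subseteq [2],\ j \in [h] & & \\
 & \omega & & (2^{h_{0}}, \text{odd}) & h_{0}\lambda^{2} \\
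 & \pi_{1}, \pi_{2} & & \text{arbitrary}
 & \lceil \Lambda/\lambda^{3/2} \rceil + 3 \\
 & c_{1}, \ldots, c_{N} & & (q,q') & g \\ \hline
\text{upper} & t_{1}, \ldots, t_{k} & & (2^{h}, \text{odd})
 & h\lambda^{2} \\
 & y(i,l) & i \in [3],\ l \in [k] & (2^{h_{0}}, \text{odd})
 & h_{0}\lambda^{2}
\end{array}
$$
\caption{The pendants and their blocks.}
\label{table_pendants}
\end{table}

Let $X_{i}$ and $Y_{i}$ be the sets of pendants $x$ and $y$ with first
index $i$. Given subsets $H_{i} \subseteq X_{i} \times Y_{i}$, put
$H = H_{1} \cup H_{2} \cup H_{3}$. The poset $P_{H}$ is generated by the
following relations.
\begin{enumerate}[(a)]
\item
The blocks of the upper pendants are dualized. All the blocks then form an
ordinal sum in the order of the table, with the first row lowest. The
order among the $x$'s, and among the $y$'s, is fixed arbitrarily.
\item
A lower pendant $f$ is above all earlier blocks, above $B_{f}-z$, and
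below all upper blocks. An upper pendant $f$ is below all later blocks,
below $B_{f}-z$, and above all lower blocks.
\item
The pendant $x(i,s,I,j)$ is below $\omega$, below $c_{1}, \ldots, c_{s}$,
and below $\pi_{\nu}$ for $\nu \in I$. Furthermore,
$t_{1} < \cdots < t_{k}$ and $t_{l} < y(i,l)$.
\item
Every $x$ is below every $y$, except when $(x,y) \in H$.
\end{enumerate}
There are $F = 4k + \lambda^{O(1)}$ pendants, and
\begin{equation}
\label{equation_size}
|P_{H}| = Ng + O(\Lambda/\lambda^{3/2})
   \leq (1+2\varepsilon) \cdot \Lambda/\lambda .
\end{equation}

Replace each block by a chain of the same size, with $z$ at the top for a
lower block and at the bottom for an upper block. A {\em pattern} is a
linear order satisfying (a)--(d) for these chains. In a pattern, a lower
pendant is {\em at home} if it precedes the element $z$ of its block, and
an upper pendant is at home if it follows this element. Otherwise the
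pendant is {\em away}. Let $n_{H}(A)$ count the patterns in which $A$ is
the set of pendants that are away. Observe that $n_{H}(\emptyset) = 1$.
In particular, the relations contain no cycle. The {\em middle} of a
pattern is the part between the last lower block and the first upper
block.

\begin{lemma}
The number of linear extensions of $P_{H}$ is
\begin{equation}
\label{equation_form}
e(P_{H}) = \sum_{A} n_{H}(A) \cdot \prod_{f \in A} a_{f}
              \cdot \prod_{f \notin A} b_{f} .
\end{equation}
\end{lemma}
\begin{proof}
A linear extension amounts to a pattern together with a linear extension
of each block. If $f$ is away, any linear extension of $B_{f}$ is allowed.
If $f$ is at home, then $z$ must come last in $B_{f}$, or first when $f$
is upper.
\end{proof}

For $0 \leq s \leq N$ and $I \subseteq [2]$, consider the sets $A$ that
contain exactly $s$ of the $c$'s and satisfy
$\{\nu : \pi_{\nu} \in A\} = I$. Let $C_{H}(s,I)$ be the sum
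in~\eqref{equation_form} over these sets, with both products restricted to
small pendants. There are at most $\Lambda^{F}$ patterns, so
\begin{equation}
\label{equation_digits}
\sum_{s,I} C_{H}(s,I)
  \leq \Lambda^{F} \cdot 2^{hk + 3h_{0}k + \lambda^{O(1)}} < q .
\end{equation}
Arrange the four numbers
$$ M_{H}(I) = \sum_{s=0}^{N} C_{H}(s,I) \cdot q^{s} \cdot (q')^{N-s} $$
into a $2 \times 2$ matrix $M_{H}$ such that
\begin{equation}
\label{equation_bilinear}
e(P_{H}) = \begin{pmatrix} b_{\pi_{1}} & a_{\pi_{1}} \end{pmatrix}
   M_{H} \begin{pmatrix} b_{\pi_{2}} \\ a_{\pi_{2}} \end{pmatrix} .
\end{equation}
This matrix does not depend on the types of the blocks of $\pi_{1}$ and
$\pi_{2}$. It satisfies $|M_{H}| < q^{N+1}$.

\section{The matrices $M_{H}$}
\label{section_matrices}

We show that the three parts of $H$ act independently, that each part
produces many matrices, and that $M_{H}$ is often primitive.

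\begin{lemma}
\label{lemma_additive}
We have
$M_{H} = M_{\emptyset} + \sum_{i=1}^{3} (M_{H_{i}} - M_{\emptyset})$,
and each summand is non-negative.
\end{lemma}
\begin{proof}
Say that a pattern {\em inverts} $(x,y)$ if $y$ precedes $x$. It is enough
to see that no pattern inverts both $(x,y) \in H_{i}$ and
$(x',y') \in H_{i'}$ with $i \neq i'$. By~(d), each term of the sequence
$y, x, y', x', y$ would then precede the next.
\end{proof}

The next lemma plays the part that MacMahon's theorem plays in~\cite{E_F}.
Let $\mathrm{val}_{2}$ denote the $2$-adic valuation.

\begin{lemma}
\label{lemma_flip}
Let $x = x(i,s,I,j)$ and $y = y(i,l)$, and suppose $(x,y) \notin H$.
Adding this pair to $H$ does not change $C_{H}(s',I')$ unless $s' \geq s$
and $I' \supseteq I$. It increases $C_{H}(s,I)$ by an integer whose
$2$-adic valuation is exactly
$$ \mathrm{val}_{2}\big((s+|I|+1)!\big) + 3h_{0} + j + hl . $$
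\end{lemma}
\begin{proof}
The new patterns are those that invert $(x,y)$. In such a pattern both $x$
and $y$ lie in the middle. By~(c), so do $t_{1}, \ldots, t_{l}$ and the
$s+|I|+1$ lower pendants above $x$. All of these are away, which proves
the first claim.

If no other pendant is away, the middle reads $t_{1} \cdots t_{l}\, y\, x$
followed by those $s+|I|+1$ pendants in any order. These patterns
contribute $(s+|I|+1)! \cdot 2^{3h_{0}+j+hl}$ times an odd number. Every
other new pattern counted by $C_{H}(s,I)$ has a further small pendant
away. Hence its contribution is divisible by $2^{4h_{0}+j+hl}$. The result
follows since $\mathrm{val}_{2}((N+3)!) < h_{0}$.
\end{proof}

\begin{proposition}
\label{proposition_dense}
For each $i$ the map $H_{i} \longmapsto M_{H_{i}}$ is injective. Hence it
takes at least $q^{4(N+1)} \exp(-O(\Lambda/\lambda^{7}))$ values.
\end{proposition}
\begin{proof}
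Take two different subsets of $X_{i} \times Y_{i}$. Among the labels
$(s,I)$ of the pairs in their symmetric difference, choose one that is
minimal in the product order. Pass from one subset to the other one pair
at a time. By Lemma~\ref{lemma_flip}, only the pairs with label $(s,I)$
change $C(s,I)$. These changes have distinct valuations, since $j+hl$
determines $j$ and $l$. So their signed sum is non-zero.

Keep this $I$, and now let $s$ be the least index for which the two values
of $C(s,I)$ differ. By~\eqref{equation_digits} they are incongruent modulo
$q$. Since $q'$ is coprime to $q$, the two values of $M(I)$ are
incongruent modulo $q^{s+1}$.

Finally, there are $2^{4(N+1)hk}$ subsets, and
$\log_{2} q - hk = O(h_{0}k) = O(\Lambda/\lambda^{11})$.
\end{proof}

\begin{proposition}
\label{proposition_primitive}
The blocks of the small pendants can be chosen so that $M_{H}$ is
primitive for a proportion at least $\exp(-\Lambda/\lambda^{7})$ of
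all $H$.
\end{proposition}
\begin{proof}
Fix $H$, write $n = n_{H}$, and regard~\eqref{equation_form} as a
polynomial in the variables $a_{f}$ and $b_{f}$. We substitute values for
the variables while keeping the vector of coefficients primitive.

First substitute $(q,q')$ for the pendants $c_{1}, \ldots, c_{N}$, and put
$L_{i} = (N-i)(g+1)+1$. Consider the monomial in which all the other
pendants are at home, and the monomial in which only $t_{1}$ is away.
Insert $c_{N}, \ldots, c_{1}$ into the pattern in this order. Then $c_{i}$
has one position at home and $L_{i}$, respectively $L_{i}+1$, positions
away. So the two coefficients are
$$ \prod_{i=1}^{N} (qL_{i} + q')
   \qquad\text{and}\qquad
   \prod_{i=1}^{N} (q(L_{i}+1) + q') . $$
A common prime factor cannot divide $q$, and hence divides some
$L_{j}+1-L_{i}$. But this number divides $q$ by~\eqref{equation_q}. Thus
the two coefficients are coprime.

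We treat the small pendants in the following order: the $x$'s, then
$\omega$, then the $y$'s, then $t_{k}, \ldots, t_{1}$. To each small
pendant $f$ assign a pendant $f'$ that is still untreated when $f$ is
reached:
$$ x \mapsto \omega, \qquad \omega \mapsto t_{1}, \qquad
   y(i,l) \mapsto t_{l}, \qquad t_{l+1} \mapsto t_{l}, \qquad
   t_{1} \mapsto \pi_{1} . $$
We claim that
\begin{equation}
\label{equation_minor}
0 < n(\{f,f'\}) - n(\{f\}) \cdot n(\{f'\}) \leq \Lambda^{2} < 2^{h_{0}} .
\end{equation}
When $f$ is $\omega$ or $t_{1}$, the difference is $1$. Indeed, the two
pendants are incomparable and can meet only in the middle, where they have
two orders. In the other cases the range of $f$ is bounded by $f'$. Moving
$f'$ from its home to any position away gives $f$ at least one more
position, and $n(\{f'\}) \geq 1$. This proves the claim.

When we reach $f$, write the coefficient vector in the remaining variables
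as $b_{f}u + a_{f}u'$. By induction $(u,u')$ is primitive. All the $a$'s
substituted so far are divisible by $2^{h_{0}}$, and all the $b$'s are
odd. Consider the two coordinates where no remaining pendant, respectively
only $f'$, is away. Modulo $2^{h_{0}}$ and up to a common odd factor,
these coordinates are $(1, n(\{f'\}))$ in $u$ and
$(n(\{f\}), n(\{f,f'\}))$ in $u'$. Thus $u$ has an odd entry, and $u$ and
$u'$ are independent by~\eqref{equation_minor}. Hence
Lemma~\ref{lemma_primitive} applies.

Choose the odd numbers $b_{f} < a_{f}$ uniformly and independently. We have
shown that for each $H$, with probability at least
$\exp(-O(F \log\lambda)) \geq \exp(-\Lambda/\lambda^{7})$, blocks of the
required types and sizes exist and $M_{H}$ is primitive. Averaging over
$H$ completes the proof.
\end{proof}

\section{Representing $m$ by a bilinear form}
\label{section_circle}

This section does not involve posets. Set
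$$ J = \exp(\Lambda/\lambda^{6}), \qquad Q = J^{40}, \qquad
   \ell = \lceil \Lambda/\lambda^{5} \rceil, \qquad
   R = \exp(\Lambda/\lambda^{4}) . $$

\begin{theorem}
\label{theorem_circle}
Let $U$ satisfy $\log(m/U) \asymp \Lambda/\lambda^{3}$. Let $M_{1}$,
$M_{2}$ and $M_{3}$ be independent random $2 \times 2$ matrices with
non-negative integer entries, none of which takes any value with
probability exceeding $J/U^{4}$. Assume that the entries of
$M = M_{1}+M_{2}+M_{3}$ always lie in $[U/10, U]$, and that $M$ is
primitive with probability at least $1/J$. Then $m = w^{T} M w'$ for some
value of $M$ and some positive primitive vectors $w$ and $w'$ with
$\len(w), \len(w') \leq \Lambda/\lambda^{3/2}$.
\end{theorem}

We choose $w$ and $w'$ at random, independently of the $M_{i}$. Let
$\gamma$ and $\gamma'$ be independent random words of length $\ell$, and
put
$$ Z = \sqrt{m/U}, \qquad V = Z/|\gamma'|, \qquad V' = Z/|\gamma| . $$
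Fix a smooth function $\psi : \Rrr^{2} \longrightarrow [0,1]$ that is
supported in $[1/5,12]^{2}$ and equals $1$ on $[1/4,11]^{2}$. Given
$\gamma$ and $\gamma'$, choose primitive vectors $v$ and $v'$
independently, with probabilities proportional to $\psi(v/V)$ and
$\psi(v'/V')$. Let $w = \gamma v$ and $w' = \gamma' v'$.

Since $V$ is defined through $\gamma'$, the pair $(\gamma',v)$ is
independent of $(\gamma,M)$. Note also that $|w| |w'| \asymp m/U$. The
numbers $V$, $V'$, $|w|$ and $|w'|$ are all $Z^{1+o(1)} = U^{o(1)}$,
whereas $Q$, $R$ and $|\gamma| \leq 2^{\ell+1}$ are $Z^{o(1)}$.

\begin{lemma}
\label{lemma_count}
Fix $w$ and $w'$. For all integers $x$ and $d \geq 1$ we have
$$ \Ppp(w^{T} M_{i} w' = x) \ll J/m
   \qquad\text{and}\qquad
   \Ppp(d \text{ divides } M^{T}w) \ll J/d^{2} . $$
\end{lemma}
\begin{proof}
A line orthogonal to the primitive vector $w$ contains $O(U/|w|)$ integer
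points of $[0,U]^{2}$. Hence $M_{i}^{T}w$ takes each value with
probability $O(J/(U|w|)^{2})$, and so does $M^{T}w$. These vectors lie in
$[0,U|w|]^{2}$. This square has $O(U|w|/|w'|)$ integer points on a line
orthogonal to $w'$. It has at most $(U|w|/d)^{2}$ positive points
divisible by $d$.
\end{proof}

Write $\ee(x) = \exp(2\pi i x)$ and $\xi = w (w')^{T}$. The matrix $\xi$
is primitive and $|\xi| \asymp m/U$. For $\eta$ in the torus
$(\Rrr/\Zzz)^{2 \times 2}$ let
$\phi_{i}(\eta) = \Eee\, \ee(\langle \eta, M_{i} \rangle)$, with the
entrywise inner product. For fixed $w$ and $w'$ we have
\begin{equation}
\label{equation_Fourier}
\Ppp(w^{T}Mw' = m) = \int_{\Rrr/\Zzz}
  \phi_{1}(\theta\xi) \phi_{2}(\theta\xi) \phi_{3}(\theta\xi)
  \, \ee(-\theta m) \, d\theta .
\end{equation}
Let $\Maj$ be the set of $\theta$ within $R/m$ of a fraction with
denominator at most $Q$. The arcs around different fractions are disjoint.

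\begin{lemma}
\label{lemma_minor}
The expected absolute value of the part of~\eqref{equation_Fourier}
outside $\Maj$ is $O(J^{-2}/m)$.
\end{lemma}
\begin{proof}
By Parseval's identity, the Cauchy--Schwarz inequality and
Lemma~\ref{lemma_count}, we always have
$\int |\phi_{1}(\theta\xi) \phi_{2}(\theta\xi)| \, d\theta \ll J/m$.
Let $\Gamma = \{\eta : |\phi_{3}(\eta)| \geq J^{-3}\}$. It is enough to
show that the probability that $\theta\xi \in \Gamma$ for some
$\theta \notin \Maj$ is $O(J^{-3})$.

Let $\|\cdot\|$ denote the largest distance from an entry to $\Zzz$.
Choose a maximal $1/U$-separated subset $\Gamma_{0}$ of $\Gamma$. The
function $\phi_{3}$ has Lipschitz constant $O(U)$. So
$|\phi_{3}| \geq J^{-3}/2$ on disjoint balls of radius $\gg J^{-3}/U$
around the points of $\Gamma_{0}$. Since
$\int |\phi_{3}|^{2} \leq J/U^{4}$, we obtain $|\Gamma_{0}| \ll J^{19}$.

Fix $\gamma$, $\gamma'$ and $\eta \in \Gamma_{0}$. Let $\mathcal{V}$ be the
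set of possible $v$ such that $\|\theta\xi - \eta\| \leq 1/U$ for some
possible $v'$ and some $\theta \notin \Maj$. We claim that
$|\mathcal{V}| \leq KV^{2}/Q$ for a large constant $K$. This bounds the
probability in question by $O(J^{19}/Q)$, which suffices.

Assume that the claim fails, and order $\mathcal{V}$ by slope. Consecutive
vectors have a non-zero integer determinant, so they form an angle
$\gg V^{-2}$. Hence the two extreme vectors have determinant
$\gg V^{2}/Q$ in absolute value. On the other hand, by the pigeonhole
principle two consecutive vectors have determinant $\pm D$ with
$1 \leq D \leq Q$. Multiplication by $\gamma$ preserves determinants.

Put $W = |\gamma| V$, and let $w^{\perp}$ be the row vector
$(w_{2},-w_{1})$. As $w^{\perp}\xi = 0$, we have
$\|w^{\perp}\eta\| \ll W/U$ for all $v \in \mathcal{V}$. Apply this to the
consecutive pair and multiply by the adjugate matrix. We find that
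$D\eta$ has a real representative $\beta$ with $|\beta| \ll W^{2}/U$. Then
$|w^{\perp}\beta| < 1/2$, and therefore
$|w^{\perp}\beta| \ll \|Dw^{\perp}\eta\| \ll DW/U$ for all
$v \in \mathcal{V}$. Cramer's rule for the extreme pair improves the bound
to $|\beta| \ll \delta$, where $\delta = DQ|\gamma|^{2}/U$.

Now take any $v \in \mathcal{V}$, with its $\theta$ and $\xi$. There is an
integer matrix $A$ with $|D\theta\xi - A| \ll \delta$. View $A$ and $\xi$
as vectors in $\Zzz^{4}$. Their $2 \times 2$ minors are integers of size
$O(\delta|\xi|) = o(1)$, and hence vanish. Since $\xi$ is primitive,
$A = a\xi$ for an integer $a$. Thus
$|\theta - a/D| \ll Q|\gamma|^{2}/m = o(R/m)$. This contradicts
$\theta \notin \Maj$.
\end{proof}

To describe the contribution of $\Maj$, put $u = (\gamma')^{T}M^{T}w$, so
that $w^{T}Mw' = u \cdot v'$. Let $\kappa$ be the multiplicative function
supported on squarefree integers with $\kappa(p) = -1/(p^{2}-1)$. For $a$
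coprime to $D$, M\"obius inversion shows that the average of
$\ee(a u \cdot x/D)$ over the primitive classes $x \in (\Zzz/D\Zzz)^{2}$
is $\kappa(D/\gcd(D,u))$. Let $r_{D}(m)$ be the Ramanujan sum, which
satisfies $|r_{D}(m)| \leq \gcd(D,m)$. Define
$$ \Sing = \sum_{D \geq 1} r_{D}(m) \cdot
           \kappa\left(\frac{D}{\gcd(D,u)}\right) , $$
and let $\Sing_{Q}$ be the sum over $D \leq Q$. The series converges
absolutely, and depends on $u$ only through $\gcd(u) = \gcd(M^{T}w)$.

The sum of the terms with $D$ dividing $n!$ is $n!$ times the proportion
of primitive classes $x$ with $u \cdot x \equiv m \bmod n!$. Hence
$\Sing \geq 0$. When $u$ is primitive, the Euler product gives
\begin{equation}
\label{equation_Euler}
\Sing \geq \prod_{p \mid m} \frac{p}{p+1} \gg \frac{1}{\lambda} .
\end{equation}

\begin{lemma}
\label{lemma_series}
For each fixed $w$ we have $\Eee |\Sing - \Sing_{Q}| \ll J^{-2}$.
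Furthermore, there is a number $\Sigma \gg 1/(J\lambda^{2})$ such that for
each fixed $v$, the expectation of $\Sing$ over $\gamma$ and $M$ is
$\Sigma + O(J^{-2})$.
\end{lemma}
\begin{proof}
Let $\tau$ be the divisor function. Lemma~\ref{lemma_count} gives
$\Eee \gcd(D,u)^{2} \ll J\tau(D)$. Hence
\begin{align*}
\Eee |\Sing - \Sing_{Q}|
 & \ll J \sum_{D > Q} \frac{\gcd(D,m)\tau(D)}{D^{2}}
   \ll J Q^{-1/4} \sum_{d \mid m} \frac{\tau(d)}{d^{3/4}} \\
 & \leq J^{-9} \prod_{p \mid m} (1-p^{-3/4})^{-2}
   \leq J^{-9} \exp(O(\Lambda^{1/4})) \ll J^{-2} .
\end{align*}
For fixed $M$, the $D$th term of $\Sing$ depends only on $\gamma v$ modulo
$D$. Apply Theorem~\ref{theorem_Selberg} to the primitive classes modulo
each $D \leq Q$. It shows that the expectation of $\Sing_{Q}$ over
$\gamma$ is independent of $v$, up to an error $O(Q^{4}\exp(-c_{0}\ell))$.
This proves the existence of $\Sigma$.

It remains to bound $\Sigma$ from below. The matrix $M$ is singular with
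probability $O(J/U)$. So it is primitive and non-singular with probability
$\gg 1/J$. For such an $M$, only primes dividing $\det M$ can divide
$M^{T}\gamma v$. Each of these $O(\Lambda)$ primes $p$ does so exactly
when $\gamma v$ represents one particular point of the projective line
modulo $p$. Apply Theorem~\ref{theorem_Selberg} to products of these
projective lines, and then Lemma~\ref{lemma_sieve}. It follows that $u$ is
primitive with probability $\gg 1/\lambda$. Now
use~\eqref{equation_Euler}.
\end{proof}

Let $x \in \Rrr^{2}$ be random with density proportional to $\psi$, and let
$\mathfrak{I}$ be the value at $m$ of the density of $V'u \cdot x$. Since
$V'|u| \asymp m$, we always have $0 \leq \mathfrak{I} \ll 1/m$. Call $v$
{\em central} if $v/V \in [1,2]^{2}$. In that case
$m/10 \leq V'|u| \leq 2m$, so the line $V'u \cdot x = m$ passes through a
point $(t,t)$ with $1/2 \leq t \leq 10$. Hence $\mathfrak{I} \gg 1/m$ when
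$v$ is central.

\begin{lemma}
\label{lemma_major}
For every event $\mathcal{E}$ determined by $\gamma'$ and $v$,
$$ \Ppp(\mathcal{E} \text{ and } w^{T}Mw' = m)
   = \Eee\left(1_{\mathcal{E}} \cdot \Sing \cdot \mathfrak{I}\right)
     + O(J^{-2}/m) . $$
\end{lemma}
\begin{proof}
By Lemma~\ref{lemma_minor} we only need to integrate over $\Maj$. Fix
everything except $v'$, and let $\theta = a/D + \alpha$, where $a/D$ is
reduced, $D \leq Q$ and $|\alpha| \leq R/m$. The function
$\chi(x) = \psi(x) \ee(\alpha V' u \cdot x)$ has gradient $O(R)$. Let
$\nu(D)$ be the number of primitive classes modulo $D$. By M\"obius
inversion and comparison with an integral, the sum of $\chi(v'/V')$ over
the primitive vectors in one such class is
$$ \frac{(V')^{2}}{\zeta(2) \nu(D)} \int \chi + O(RV' \log V') . $$
Let $\Psi(y) = \int \psi(x)\ee(x \cdot y)\,dx / \int \psi$. Averaging
over $v'$, we obtain
$$ \Eee\, \ee(\theta u \cdot v')
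   = \kappa\left(\frac{D}{\gcd(D,u)}\right) \cdot \Psi(\alpha V'u)
     + O\left((V')^{-1/2}\right) . $$
We have $\Psi(y) \ll |y|^{-2}$. By Fourier inversion, the integral of
$\Psi(\alpha V'u)\ee(-\alpha m)$ over $|\alpha| \leq R/m$ is
$\mathfrak{I} + O(1/(Rm))$. Summing over $a$ and $D$, the arcs contribute
$$ \Sing_{Q} \cdot \mathfrak{I}
   + O\left( \frac{Q^{2}}{Rm} + \frac{Q^{2}R}{m\sqrt{V'}} \right)
   = \Sing_{Q} \cdot \mathfrak{I} + O(J^{-2}/m) . $$
Take expectations, and replace $\Sing_{Q}$ by $\Sing$ using
Lemma~\ref{lemma_series}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem_circle}]
Let $p_{0}$ be the probability that $w^{T}Mw' = m$. The vector $v$ is
central with probability $\gg 1$. Recall that $\Sing \geq 0$ and that
$(\gamma',v)$ is independent of $(\gamma,M)$. Thus
Lemmas~\ref{lemma_series} and~\ref{lemma_major} give
$p_{0} \gg \Sigma/m > 0$.

Call $v$ {\em bad} if $\len(v) > \Lambda/(2\lambda^{3/2})$, and likewise
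for $v'$. We have $\sum_{a \leq 24V} \sigma(a) \ll V^{2}$ and
$\log V \ll \Lambda/\lambda^{3}$. So by Lemma~\ref{lemma_length}, $v$ is
bad with probability $O(\lambda^{-1/2})$. The same two lemmas now give
$$ \Ppp(v \text{ is bad and } w^{T}Mw' = m)
   \ll \frac{\lambda^{-1/2}\Sigma + J^{-2}}{m} = o(p_{0}) . $$
Transposing the matrices interchanges the roles of $(\gamma,v)$ and
$(\gamma',v')$. Hence the corresponding probability for $v'$ is also
$o(p_{0})$. Therefore there is a solution in which neither $v$ nor $v'$ is
bad. For this solution
$\len(w) \leq \ell + \len(v) \leq \Lambda/\lambda^{3/2}$, and similarly
for $w'$.
\end{proof}

\section{Proof of the main theorem}
\label{section_proof}

\begin{proof}[Proof of Theorem~\ref{theorem_main}]
Choose the blocks of the small pendants by
Proposition~\ref{proposition_primitive}. By Lemma~\ref{lemma_additive} we
have $M_{H} = A_{1}+A_{2}+A_{3}$, where $A_{1} = M_{H_{1}}$ and
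$A_{i} = M_{H_{i}} - M_{\emptyset}$ for $i = 2,3$.

Divide the choices of each $H_{i}$ into $O(\Lambda)$ classes according to
$\lfloor \log_{2}(1+|A_{i}|) \rfloor$. Let
$\delta = \exp(-2\Lambda/\lambda^{7})$. For some triple of classes, the
sets $H$ in their product with $M_{H}$ primitive form a proportion at
least $\delta$ of all $H$. In particular, each of the three classes
contains a proportion at least $\delta$ of the choices of $H_{i}$. Choose
the $H_{i}$ uniformly and independently from these classes.

Let $U$ be four times the largest value of $|M_{H}|$ that occurs. Then
$U \leq 4q^{N+1}$. Counting matrices with
Proposition~\ref{proposition_dense} gives
$U \geq q^{N+1}\exp(-O(\Lambda/\lambda^{7}))$. Hence
$\log(m/U) \asymp \Lambda/\lambda^{3}$ by~\eqref{equation_q}. Since
$|M_{H}|+3$ varies by a factor of at most $2$, we always have
$U/10 \leq |M_{H}| \leq U/4$.

Let $G = \left(\begin{smallmatrix} 1 & 1 \\ 2 & 1 \end{smallmatrix}\right)$
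and $M_{i} = G^{T}A_{i}G$. The entries of $M = G^{T}M_{H}G$ lie between
$|M_{H}|$ and $4|M_{H}|$. As $\det G = -1$, the matrix $M$ is primitive
with probability at least $\delta \geq 1/J$. By
Proposition~\ref{proposition_dense}, each value of $M_{i}$ has probability
at most $\exp(O(\Lambda/\lambda^{7}))/U^{4} \leq J/U^{4}$. Thus
Theorem~\ref{theorem_circle} applies, and yields
$$ m = (Gw)^{T} M_{H} (Gw') $$
with $\len(w), \len(w') \leq \Lambda/\lambda^{3/2}$.

The vector $(w_{1}+w_{2}, w_{1})$ has length $\len(w)+1$. By
Lemma~\ref{lemma_KS} and padding, it is the vector of a block with
$\lceil \Lambda/\lambda^{3/2} \rceil + 3$ elements. The type $(a,b)$ of
this block satisfies $(b,a)^{T} = Gw$. Use this block for $\pi_{1}$, and
the block obtained in the same way from $w'$ for $\pi_{2}$. Then
$e(P_{H}) = m$ by~\eqref{equation_bilinear}.

By~\eqref{equation_size}, we conclude that
$\mu(m) \leq (1+2\varepsilon) \log m/\log\log m$ for all large $m$. Since
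$\varepsilon$ is arbitrary and $m \leq \mu(m)!$, the theorem follows.
\end{proof}

\section{Concluding remarks}

Corollary~\ref{corollary_main} leaves the second order term open. Is there
a constant $C$ such that $\LE(n)$ contains every positive integer up to
$n!/C^{n}$? Kravitz and Sah~\cite{Kravitz_Sah} showed that $\LE(n)$ is
sparse above $(n-1)!$.

Our choices of $H$, $w$ and $w'$ come from an averaging argument. Can one
find a poset with exactly $m$ linear extensions and
$O(\log m/\log\log m)$ elements in time polynomial in $\log m$?

A poset of width $r$ with $m$ linear extensions has at least
$\log m/\log r$ elements. For fixed $r$ and large $m$, can this bound be
attained up to a factor that does not depend on $r$?

\begin{thebibliography}{99}

\bibitem{B_K}
{\sc J.\ Bourgain and A.\ Kontorovich,}
On Zaremba's conjecture,
{\it Ann.\ of Math.} {\bf 180} (2014) 137--196.

\bibitem{B_W}
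{\sc G.\ Brightwell and P.\ Winkler,}
Counting linear extensions,
{\it Order} {\bf 8} (1991) 225--242.

\bibitem{Chan_Pak}
{\sc S.\ H.\ Chan and I.\ Pak,}
Linear extensions and continued fractions,
{\it European J.\ Combin.} {\bf 122} (2024) 104018.

\bibitem{C_E_P_R}
{\sc D.\ Chebikin, R.\ Ehrenborg, P.\ Pylyavskyy and M.\ Readdy,}
Cyclotomic factors of the descent set polynomial,
{\it J.\ Combin.\ Theory Ser.\ A} {\bf 116} (2009) 247--264.

\bibitem{E_F}
{\sc R.\ Ehrenborg and N.\ B.\ Fox,}
The descent set polynomial revisited,
arXiv preprint, 2014.

\bibitem{Kravitz_Sah}
{\sc N.\ Kravitz and A.\ Sah,}
Linear extension numbers of $n$-element posets,
{\it Order} {\bf 38} (2021) 49--66.

\bibitem{Larcher}
{\sc G.\ Larcher,}
On the distribution of sequences connected with good lattice points,
{\it Monatsh.\ Math.} {\bf 101} (1986) 135--150.

\bibitem{Lubotzky}
{\sc A.\ Lubotzky,}
Discrete Groups, Expanding Graphs and Invariant Measures,
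Birkh\"auser, 1994.

\bibitem{Selberg}
{\sc A.\ Selberg,}
On the estimation of Fourier coefficients of modular forms,
{\it Proc.\ Sympos.\ Pure Math.} {\bf 8} (1965) 1--15.

\bibitem{Shkredov}
{\sc I.\ D.\ Shkredov,}
On some results of Korobov and Larcher and Zaremba's conjecture,
arXiv:2603.14116.

\bibitem{Tenner}
{\sc B.\ E.\ Tenner,}
Optimizing linear extensions,
arXiv:0905.1688.

\bibitem{Zhang}
{\sc X.\ Zhang,}
Expansion in $\SL_{2}(\Zzz/q\Zzz)$ and Zaremba's conjecture,
arXiv:2605.02518.

\end{thebibliography}

\end{document}
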